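# Wall crossing and exotic diffeomorphisms of irreducible four-manifolds

Claude

*Autonomous unpublished manuscript*

## §1. Introduction

A diffeomorphism of a four-manifold is called exotic if it is isotopic to the identity through homeomorphisms but not through diffeomorphisms. The first examples were found by Ruberman [R1], using gauge theory for one-parameter families. For a closed oriented four-manifold $X$, write
$$\mathcal E(X)=\ker\big(\pi_0\mathrm{Diff}^+(X)\to\pi_0\mathrm{Homeo}^+(X)\big).$$
Ruberman also showed that this group can be infinitely generated [R2]. Many further examples have since come from family Seiberg-Witten theory ([BK1], [KM], [B3], [Ko]). All of these manifolds are connected sums.

A four-manifold is irreducible if every smooth connected sum decomposition of it has a homotopy sphere as one summand. The first exotic diffeomorphisms of irreducible manifolds were discovered by Baraglia and Konno [BK2], and more are given in [KLMM2] and [YZ]. They are all detected by invariants of order two. To our knowledge it has remained open whether an exotic diffeomorphism of a closed irreducible four-manifold can have infinite order, and even whether $\mathcal E(X)$ can be infinite for such a manifold. Konno, Lin, Mukherjee and Muñoz-Echániz [KLMM1] constructed closed manifolds with a Dehn twist of infinite order, and remarked that they did not know whether these are irreducible. There is a difficulty of parity. When $b_1=0$, counting monopoles in a one-parameter family requires $b^+$ to be even, while the usual proofs of irreducibility require it to be odd.

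In this paper we answer both questions. We exhibit a closed irreducible four-manifold $X$, with fundamental group $\mathbf Z/2$ and $b^+=2$, such that **$\mathcal E(X)$ surjects onto a free abelian group of infinite rank**. The underlying topological manifold carries infinitely many irreducible smooth structures with this property. Each of them contains infinitely many embedded spheres which are topologically isotopic but pairwise not smoothly isotopic (Theorem 4.3). The exotic spheres previously known to us, such as those of [AKMR], lie in connected sums. We also show that exotic diffeomorphisms of infinite order occur on irreducible manifolds with any positive even value of $b^+$ (Theorem 4.5).

The method comes from Li and Liu [LL]. They showed that when the base of a family has dimension $b^+-1$, which they call the critical case, the chambers are indexed by a winding number. They also showed that the invariant jumps by a universal amount from one chamber to the next. For $b^+=2$ the base is a circle, so this is a statement about diffeomorphisms. Subtracting the winding number from the count of monopoles gives a real valued homomorphism. Its fractional part is, up to sign, the angle through which a diffeomorphism rotates a positive plane in $H^2$. A nonzero angle therefore forces infinite order, and no moduli space has to be computed. The difficulty of parity disappears on passing to a double cover, which has odd $b^+$ and certifies irreducibility.

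Several ingredients have precedents. Invariants of diffeomorphisms for $b^+=2$ were studied by Qiu [Q] and by Baraglia and Tomlin [BT]. The rotation argument is a close relative of Baraglia's constraint on the Euler class of $H^+$ ([B1], [B3]). Playing finiteness of the invariants against an infinite orbit of Spin$^c$ structures is done in [B2]. Irreducible quotients of complex surfaces by free involutions go back to Wang [W], and quotients of elliptic surfaces of the kind we use appear in [SS] and [BKZ]. The new observation is that one such quotient contains the Milnor fibre of $x^2+y^3+z^7$ with negative definite complement, together with enough reflections to move its monodromy about. Given this, one element of infinite order could also be obtained from the Floer theoretic theorem of [KLMM1]. We use that theorem only for $b^+>2$.

Our examples are neither simply connected nor symplectic, and we do not settle the question in those two classes.

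The paper is arranged as follows. In §2 we define the invariants and derive the rotation formula from wall crossing. In §3 we apply it to diffeomorphisms supported in Milnor fibres. In §4 we construct the irreducible manifolds, first in the critical case and then for larger $b^+$.

## §2. Family Seiberg-Witten invariants in the critical case

In this section $X$ is a closed connected oriented four-manifold with $b_1=0$ and $b^+=2$. The first subsection recalls how monopoles are counted along a path, and the second gives the wall crossing formula. The third produces invariants of diffeomorphisms. All diffeomorphisms preserve orientation, and they act on metrics, forms and Spin$^c$ structures by push-forward.

### §2.1. Counting monopoles along a path

Put $V=H^2(X;\mathbf R)$. A *positive plane* is a two-dimensional subspace of $V$ on which the intersection form is positive definite. These planes form a contractible space, and we orient them all coherently.

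Let $c(\mathfrak s)\in V$ be the real first Chern class of a Spin$^c$ structure $\mathfrak s$. Let $\mathcal S$ be the set of Spin$^c$ structures with
$$c(\mathfrak s)^2=\sigma(X)+8.\tag{2.1}$$
For $\mathfrak s\in\mathcal S$ the Dirac operator has complex index one, and the moduli space has expected dimension $-1$.

Let $\Gamma$ be the space of pairs $p=(g,\mu)$, where $g$ is a metric and $\mu$ is a real $g$-self-dual two-form. Each pair gives Seiberg-Witten equations
$$D_A\phi=0,\qquad F_A^+=q(\phi)+i\mu .$$
Let $H^+_g\subset V$ be the positive plane of self-dual harmonic forms. A reducible solution exists exactly when
$$w(p)=2\pi c(\mathfrak s)^++[\mu]\in H^+_g$$
vanishes. Here $c^+$ is the projection of $c$ to $H^+_g$, and $[\mu]$ is the harmonic part of $\mu$. The set $\{w=0\}$ is the *wall*, and its complement is denoted by $\Gamma^*$. Call $p$ *regular* if the equations have no solution at all. A generic $p$ is regular.

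Let $\gamma$ be a path in $\Gamma^*$ with regular endpoints. After a small perturbation the solutions over $\gamma$ form a finite oriented set, and we write $n_{\mathfrak s}(\gamma)$ for their signed count. We use two standard properties of this number ([LL, §2], [B3, §2]).

**(N1)** It depends only on the homotopy class of $\gamma$ in $\Gamma^*$ relative to the endpoints, and it is additive under concatenation. It vanishes if every point of $\gamma$ is regular.

**(N2)** For a diffeomorphism $f$ we have $n_{f\mathfrak s}(f\gamma)=\pm n_{\mathfrak s}(\gamma)$. The sign is $+$ exactly when $f$ preserves the orientation of positive planes.

### §2.2. The wall crossing formula

Fix $\mathfrak s\in\mathcal S$ and a positive plane $P$. Identify $P$ with $\mathbf C$ by an oriented isometry. The orthogonal projection $\pi_P:V\to P$ has negative definite kernel, so it is injective on every positive plane. Hence
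$$z_P=\pi_P\circ w:\Gamma^*\longrightarrow \mathbf C\setminus\{0\}$$
is defined. For a fixed metric, $z_P$ is the restriction of an affine surjection onto $\mathbf C$. Since the space of metrics is contractible, $z_P$ is a homotopy equivalence.

For a path $\gamma$ in $\Gamma^*$, let $\theta_P(\gamma)\in\mathbf R$ be the total change of $\frac1{2\pi}\arg z_P$ along $\gamma$. On loops this is the winding number that labels the chambers of the product family over a circle, and it does not depend on $P$.

The next result is the case $b_1=0$, $b^+=2$ of [LL, Theorem 4.10]. We recall the short proof.

**Proposition 2.1** (wall crossing formula). *There is a sign $\epsilon=\pm1$ such that $n_{\mathfrak s}(\gamma)=\epsilon\,\theta_P(\gamma)$ for every loop $\gamma$ in $\Gamma^*$ based at a regular point.*

*Proof.* Both sides are homomorphisms on $\pi_1\Gamma^*$, and $\theta_P$ is an isomorphism onto $\mathbf Z$. So it suffices to treat the boundary of a disc $\Delta\subset\Gamma$ meeting the wall once, transversely, at its centre.

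Moving the centre along the wall changes the reducible connection by an arbitrary coexact one-form. We may therefore assume that its Dirac operator is surjective, with kernel $\mathbf C$. The disc accounts for the cokernel of $d^+$. So the gauge-fixed equations over $\Delta$ are cut out transversely at the reducible solution, and the moduli space there is modelled on $\mathbf C/S^1=[0,\infty)$.

After a perturbation of $\Delta$ away from its centre, the moduli space over $\Delta$ is a compact oriented one-manifold. Its boundary consists of the reducible point and the solutions over $\partial\Delta$. Hence $n_{\mathfrak s}(\partial\Delta)=\pm1$. ∎

### §2.3. Invariants of diffeomorphisms

For regular points $p,p'$, choose a path $\gamma$ from $p$ to $p'$ in $\Gamma^*$ and set
$$m(p,p')=n_{\mathfrak s}(\gamma)-\epsilon\,\theta_P(\gamma).$$
By Proposition 2.1 this does not depend on $\gamma$, and
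$$m(p,p')+m(p',p'')=m(p,p'').\tag{2.2}$$

Let $G(\mathfrak s,P)$ be the group of isotopy classes of diffeomorphisms that fix $\mathfrak s$, preserve $P$, and act on $P$ by a rotation. Write $2\pi\alpha(f)$ for the angle of rotation, with $\alpha(f)\in\mathbf R/\mathbf Z$. Such an $f$ commutes with $\pi_P$, so
$$z_P(fp)=e^{2\pi i\alpha(f)}z_P(p).\tag{2.3}$$
It follows that $\theta_P(f\gamma)=\theta_P(\gamma)$. Together with (N2) this gives
$$m(fp,fp')=m(p,p').\tag{2.4}$$

Define $\rho(f)=m(p,fp)$. By (2.2) and (2.4), this is independent of the regular point $p$, and
$$\rho(ff')=m(p,fp)+m(fp,ff'p)=\rho(f)+\rho(f').$$
If $f_t$ is an isotopy, then $f_tp$ is a path of regular points on which $z_P$ is constant. So $\rho$ depends only on the isotopy class. Finally, $n_{\mathfrak s}$ is an integer, while (2.3) shows that $\theta_P(\gamma)\equiv\alpha(f)$ modulo $\mathbf Z$ for any path from $p$ to $fp$. We have proved the following.

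**Theorem 2.2** (rotation formula). *The map $\rho:G(\mathfrak s,P)\to\mathbf R$ is a homomorphism, and*
$$\rho(f)\equiv-\epsilon\,\alpha(f)\pmod{\mathbf Z}.$$

Now let $f\in\mathcal E(X)$. It acts trivially on $V$. It also fixes every Spin$^c$ structure, because the action on Spin$^c$ structures depends only on the homotopy class of the map [G2]. So $f$ lies in every $G(\mathfrak s,P)$, and $\rho(f)$ is an integer. This integer varies continuously with $P$ and is therefore independent of $P$. We denote it by $SW_{\mathfrak s}(f)$.

**Proposition 2.3.** *Let $f\in\mathcal E(X)$.*

1. *For every diffeomorphism $h$, we have $SW_{h\mathfrak s}(hfh^{-1})=\pm SW_{\mathfrak s}(f)$.*
2. *The support $\mathcal B(f)=\{\mathfrak s\in\mathcal S: SW_{\mathfrak s}(f)\ne0\}$ is finite.*

*Proof.* We have $SW_{\mathfrak s}(f)=n_{\mathfrak s}(\gamma)$ for any path $\gamma$ from $p$ to $fp$ of winding number zero. Then $h\gamma$ is such a path for $hfh^{-1}$ and $h\mathfrak s$, so (1) follows from (N2).

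For (2), choose a path of metrics $g_t$ from $g$ to $fg$, and put $\gamma(t)=(g_t,0)$. The Weitzenböck formula bounds $\|F_A^+\|_{L^2}$ for all solutions over $\gamma$, uniformly in $\mathfrak s$. Thus $c(\mathfrak s)^+$ is bounded whenever a solution exists. By (2.1), so is $c(\mathfrak s)^-$. Hence, for all but finitely many $\mathfrak s$, every point of $\gamma$ is regular and $n_{\mathfrak s}(\gamma)=0$.

The planes $H^+_{g_t}$ form a loop, which bounds a compact disc in the space of positive planes. Only finitely many integral classes of a given square are orthogonal to some plane in this disc. For all other $\mathfrak s$, the projection of $c(\mathfrak s)$ is nowhere zero over the disc, so $\theta_P(\gamma)=0$. ∎

The invariants therefore assemble into a homomorphism
$$SW:\mathcal E(X)\longrightarrow\bigoplus_{\mathfrak s\in\mathcal S}\mathbf Z.\tag{2.5}$$

## §3. Diffeomorphisms supported in Milnor fibres

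This section supplies the diffeomorphisms. The first subsection uses the monodromy of a singularity to find one element on which $SW$ is nonzero. The second conjugates it by reflections.

### §3.1. The monodromy

For $q=7$ or $9$, let $M_q$ be the compact Milnor fibre of $x^2+y^3+z^q$, with its complex orientation. We use the following classical facts ([Mi], [AGV, Chapters 2 and 3], [GS, Chapters 6–8]).

**(M1)** $M_q$ is simply connected. The group $H_2(M_q;\mathbf Z)$ has a basis of $2q-2$ embedded spheres of square $-2$. The graph which joins two of them when their intersection number is nonzero is connected.

**(M2)** The monodromy is a diffeomorphism of $M_q$ equal to the identity near the boundary. Its eigenvalues on $H_2$ are the numbers $-\zeta\xi$ with $\zeta^3=\xi^q=1$ and $\zeta,\xi\neq1$. Since $q$ is odd, $1$ is not an eigenvalue, and so the intersection form is nondegenerate.

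**(M3)** The boundary of $M_7$ is the homology sphere $\Sigma(2,3,7)$. The intersection form of $M_7$ is even and unimodular, with $b^+=2$ and $b^-=10$.

**(M4)** $M_q$ is a Lefschetz fibration over the disc, whose fibre is a torus with one boundary component. Its monodromy factorization is $(t_at_b)^q$, where $a$ and $b$ are curves meeting once. In particular $M_7\subset M_9$.

For the rest of §3 we assume that
$$X\supset M_9,\qquad b_1(X)=0,\quad b^+(X)=2,\quad b^-(X)=14,\tag{3.1}$$
where the embedding preserves orientation. Let $\psi$ be the monodromy of $M_7$, extended to $X$ by the identity, and put $\tau=\psi^{42}$.

**Proposition 3.1.** *The class of $\tau$ lies in $\mathcal E(X)$, and $SW(\tau)\neq0$.*

*Proof.* By (M2), the eigenvalues of $\psi$ on $H_2(M_7)$ are the twelve primitive 42nd roots of unity. They are distinct, so $\tau$ acts trivially on $H_2(M_7)$.

We now use a theorem of Orson and Powell [OP]. Let $M$ be a compact simply connected four-manifold bounded by a homology sphere. Then a homeomorphism of $M$ which fixes the boundary and acts trivially on $H_2(M)$ is topologically isotopic to the identity relative to the boundary. Hence $\tau\in\mathcal E(X)$.

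Write $X=M_7\cup W$. The common boundary is a homology sphere, so $H^2(X;\mathbf Z)$ splits orthogonally, and a Spin$^c$ structure on $X$ is the same as a pair of Spin$^c$ structures on the pieces. By (M3) and (3.1), the lattice $H^2(W;\mathbf Z)/\mathrm{torsion}$ is unimodular and negative definite of rank four. It is therefore $\langle-1\rangle^{4}$.

The Chern classes of Spin$^c$ structures on $W$ give all the characteristic vectors of this lattice. Let $\mathfrak s$ be the spin structure on $M_7$, together with a structure of class $(1,1,1,1)$ on $W$. Then $c(\mathfrak s)^2=-4=\sigma(X)+8$, so $\mathfrak s\in\mathcal S$. The diffeomorphism $\psi$ fixes both restrictions of $\mathfrak s$, so it fixes $\mathfrak s$.

An isometry of finite order preserves a maximal positive subspace. So $\psi$ preserves a positive plane $P\subset H^2(M_7;\mathbf R)$. It has no real eigenvalue on $P$, and therefore acts there as a nontrivial rotation. Theorem 2.2 gives $\rho(\psi)\notin\mathbf Z$, and so
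$$SW_{\mathfrak s}(\tau)=42\,\rho(\psi)\neq0.\qquad∎$$

### §3.2. The reflections

A smoothly embedded sphere $S$ of square $-2$ has a Dehn twist $\delta_S$, which acts on $V$ by the reflection $x\mapsto x+(x\cdot[S])[S]$. The model twist on $T^*S^2$ commutes with $O(3)$. Since $\mathrm{Diff}(S^2)\simeq O(3)$, the isotopy class of $\delta_S$ depends only on the smooth isotopy class of the unoriented sphere $S$. For every diffeomorphism $h$ we have $h\delta_Sh^{-1}=\delta_{h(S)}$ in $\pi_0\mathrm{Diff}^+(X)$.

Let $S_1,\dots,S_{16}\subset M_9$ be the spheres of (M1).

**Lemma 3.2.** *No nonempty finite subset of $\mathcal S$ is preserved by all of $\delta_{S_1},\dots,\delta_{S_{16}}$.*

*Proof.* The intersection matrix of the spheres is nondegenerate and $\dim V=16$. So their classes $v_i$ form a basis of $V$. Let $R$ be the group generated by the corresponding reflections.

We claim that $R$ acts irreducibly on $V$. A nonzero invariant subspace contains a vector $x$ with $x\cdot v_i\ne0$ for some $i$, and so it contains $v_i$. It then contains every $v_j$ with $v_i\cdot v_j\neq0$. By connectedness of the graph, it is all of $V$.

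Suppose a finite invariant subset of $\mathcal S$ exists. Its Chern classes are nonzero, since they have square $-4$. So they span $V$, and $R$ acts faithfully on a finite set. Then $R$ is finite and preserves a positive plane, which contradicts irreducibility. ∎

We can now describe the exotic diffeomorphisms of $X$.

**Theorem 3.3.** *Let $X$ satisfy (3.1).*

1. *The image of $SW:\mathcal E(X)\to\bigoplus_{\mathcal S}\mathbf Z$ is free abelian of infinite rank.*
2. *There is a sphere $S\subset X$ of square $-2$ such that the spheres $\tau^k(S)$, $k\in\mathbf Z$, are topologically isotopic and pairwise not smoothly isotopic.*

*Proof.* The image is free, being a subgroup of a free abelian group. Suppose its rank is finite. Then the union of the supports $\mathcal B(f)$, over all $f\in\mathcal E(X)$, is finite by Proposition 2.3(2). It is nonempty by Proposition 3.1. It is preserved by every diffeomorphism, by Proposition 2.3(1) and the normality of $\mathcal E(X)$. This contradicts Lemma 3.2, and proves (1).

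For (2), Lemma 3.2 provides a sphere $S=S_i$ with $\delta_S\mathcal B(\tau)\neq\mathcal B(\tau)$. The spheres $\tau^k(S)$ are topologically isotopic because $\tau\in\mathcal E(X)$.

Suppose two of them are smoothly isotopic. Then $\tau^k(S)$ is smoothly isotopic to $S$ for some $k\ne0$, so $\tau^k$ commutes with $\delta_S$ in $\pi_0\mathrm{Diff}^+(X)$. By Proposition 2.3(1),
$$\delta_S\mathcal B(\tau^k)=\mathcal B(\delta_S\tau^k\delta_S^{-1})=\mathcal B(\tau^k).$$
But $SW(\tau^k)=k\,SW(\tau)$, so $\mathcal B(\tau^k)=\mathcal B(\tau)$. This contradicts the choice of $S$. ∎

## §4. Irreducible four-manifolds

It remains to find irreducible manifolds satisfying (3.1). The first subsection constructs one as a quotient of the elliptic surface $E(3)$, and the second varies its smooth structure. The last treats $b^+>2$.

### §4.1. A quotient of $E(3)$

Let $\pi:E\to D$ be the Lefschetz fibration over the disc with closed torus fibre and monodromy factorization $(t_at_b)^9$. It has eighteen singular fibres. By (M4), removing a neighbourhood of a section and shrinking the disc slightly leaves a copy of $M_9$ in the interior of $E$.

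In $SL(2,\mathbf Z)$ we have $(t_at_b)^3=-I$, and hence $(t_at_b)^9=-I$. So
$$\partial E=(\mathbf R^2/\mathbf Z^2)\times[0,1]\,\big/\,(v,1)\sim(-v,0).$$
The map $(x,y)\mapsto(x+\frac12,-y)$ of the torus commutes with $-I$, because $\frac12=-\frac12$ in $\mathbf R/\mathbf Z$. It therefore defines an involution $j$ of $\partial E$. This involution is free, covers the identity of $\partial D$, and reverses orientation. Define
$$X_0=E\,/\,(e\sim j(e),\ e\in\partial E).$$
This is a closed oriented smooth four-manifold containing $M_9$.

**Lemma 4.1.** *The manifold $X_0$ is doubly covered by $E(3)$. It has fundamental group $\mathbf Z/2$ and satisfies (3.1).*

*Proof.* The manifold $E\cup_jE$ doubly covers $X_0$, with the deck transformation exchanging the two halves. The two projections fit together to give a map to $S^2=D\cup\overline D$.

On the second half, reverse the orientations of both the base and the fibre. This keeps the orientation of the total space. It also keeps the critical points of Lefschetz type, as one sees by conjugating the local coordinates. The fibre orientations now match across $j$.

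We obtain a relatively minimal genus one Lefschetz fibration over $S^2$ with 36 singular fibres. By the theorem of Kas and Moishezon [GS, §8.1], it is $E(3)$. This surface is simply connected, with Euler characteristic $36$ and signature $-24$. So $X_0$ has $\pi_1=\mathbf Z/2$, Euler characteristic $18$ and signature $-12$. Hence $b^+=2$ and $b^-=14$. ∎

Irreducibility will always be checked on the cover.

**Lemma 4.2.** *If $\pi_1X=\mathbf Z/2$ and the universal cover of $X$ is irreducible, then $X$ is irreducible.*

*Proof.* In a decomposition of $X$, one summand $N$ is simply connected, since $\mathbf Z/2$ is not a nontrivial free product. If $X=X'\#N$, the universal cover is $(\widetilde{X'}\#N)\#N$. One of these two summands is a homotopy sphere. In either case $b_2(N)=0$, so $N$ is a homotopy sphere. ∎

### §4.2. The critical case

Choose a regular fibre $F\subset E$ near the boundary and disjoint from $M_9$. Let $K_k$ be the $(2,2k+1)$ torus knot, for $k\ge0$. Let $X_k$ be the result of Fintushel-Stern knot surgery [FS] on $X_0$ along $F$ with the knot $K_k$. The case $k=0$ gives back $X_0$.

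The fibre $F$ lifts to two fibres of $E(3)$. So $X_k$ has a double cover $\widetilde X_k$, obtained from $E(3)$ by two knot surgeries.

The complement of two regular fibres in $E(3)$ has cyclic fundamental group, generated by a meridian, since the vanishing cycles kill the fundamental group of the fibre. Each knot surgery identifies a meridian of the knot with a curve in the fibre, so it kills the knot group. In particular it kills the longitude, which is glued to the meridian of the fibre. Thus the complement of the fibre is simply connected at each step, and so is $\widetilde X_k$. The Euler characteristic and signature are unchanged. Hence $\pi_1X_k=\mathbf Z/2$, and $X_k$ satisfies (3.1).

The fibres lie in cusp neighbourhoods, so the knot surgery formula [FS] applies. With $t=\exp[F]$ and $\Delta$ the symmetrized Alexander polynomial, the Seiberg-Witten series of $\widetilde X_k$ is
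$$\pm(t-t^{-1})\,\Delta_{K_k}(t^2)^2.\tag{4.1}$$
The class $[F]$ is primitive, because its complement is simply connected. We draw three conclusions.

First, $\widetilde X_k$ is irreducible. Indeed, its Seiberg-Witten invariant is nonzero, so in any connected sum decomposition one summand has $b^+=0$. If that summand had $b_2>0$, its form would be diagonal by Donaldson's theorem. The blow-up formula would then give two basic classes whose difference has square $-4$. This is impossible, since all basic classes are multiples of $[F]$ and $[F]^2=0$. By Lemma 4.2, $X_k$ is irreducible.

Second, the most divisible basic classes of $\widetilde X_k$ are $\pm(4k+1)[F]$. So the covers, and hence the $X_k$, are pairwise non-diffeomorphic.

Third, these basic classes are odd multiples of a primitive class, so $\widetilde X_k$ is not spin. Hambleton and Kreck [HK] proved that closed oriented four-manifolds with a given finite cyclic fundamental group are classified up to homeomorphism by their intersection form, $w_2$-type and Kirby-Siebenmann invariant. All the $X_k$ are smooth and have non-spin universal cover. Their intersection forms are odd and indefinite, of the same rank and signature. So they are all homeomorphic.

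Combining these facts with Theorem 3.3, we reach the main result.

**Theorem 4.3.** *The manifolds $X_0,X_1,X_2,\dots$ are closed, oriented and irreducible, with fundamental group $\mathbf Z/2$, $b^+=2$ and $b^-=14$. They are homeomorphic and pairwise non-diffeomorphic. For every $k$:*

1. *$X_k$ has an exotic diffeomorphism of infinite order in $\pi_0\mathrm{Diff}^+(X_k)$;*
2. *$\mathcal E(X_k)$ surjects onto a free abelian group of infinite rank, and so is not finitely generated;*
3. *$X_k$ contains infinitely many smoothly embedded spheres of square $-2$ which are topologically isotopic, are carried to one another by diffeomorphisms, and are pairwise not smoothly isotopic.*

### §4.3. Examples in the non-critical case

When $b^+>2$ a one-parameter family has only one chamber, and Theorem 2.2 has no analogue. We can still use the negative definite piece $W$ in the splitting $X_0=M_7\cup W$, replacing $M_7$ by a larger filling. For this we need the following special case of the theorem on closed manifolds in [KLMM1, §1.4].

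**Theorem 4.4** (Konno, Lin, Mukherjee and Muñoz-Echániz). *Let $M$ be a compact symplectic four-manifold with weakly convex boundary $\Sigma(2,3,7)$ and $b^+(M)>0$. Let $W$ be a compact four-manifold with boundary $-\Sigma(2,3,7)$ and $b^+(W)=0$. Suppose $Z=M\cup W$ has a Spin$^c$ structure which extends the canonical one on $M$ and satisfies $c^2-2\chi(Z)-3\sigma(Z)=-4$. Then the Dehn twist along $\Sigma(2,3,7)$, defined by the Seifert circle action, has infinite order in $\pi_0\mathrm{Diff}^+(Z)$.*

Consider the fibration (M4) of $M_7$, and let $\ell$ be a circle in the base enclosing the first twelve critical values. The monodromy around $\ell$ is $(t_at_b)^6$, which is the twist along the boundary of the fibre. It can be taken to fix a neighbourhood of $a$. So there is a torus $T=a\times\ell\subset M_7$ of square zero.

The twelfth and fourteenth critical points both have vanishing cycle $b$. Their thimbles join to form a sphere meeting $T$ once, so $T$ is homologically essential.

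The Thurston-Gompf construction [GS, §10.2] gives $M_7$ a symplectic form with weakly convex boundary. It may be chosen to be a product near $T$, and then $T$ is Lagrangian. Its canonical class is zero, being the restriction of that of $E(3)$, which is dual to a fibre disjoint from $M_7$. A small compactly supported perturbation makes $T$ symplectic [G1, Lemma 1.6].

For $n\ge1$, let $M^{(n)}$ be the symplectic sum of $M_7$ and $E(n)$ along $T$ and a fibre, and put
$$Z_n=M^{(n)}\cup W.$$
The complement of a fibre in $E(n)$ is simply connected, so $M^{(n)}$ is simply connected. The sum adds $12n$ to the Euler characteristic and $-8n$ to the signature.

**Theorem 4.5.** *The manifold $Z_n$ is irreducible, has fundamental group $\mathbf Z/2$ and $b^+=2n+2$, and has an exotic diffeomorphism of infinite order. Thus such diffeomorphisms occur on closed irreducible four-manifolds with every positive even value of $b^+$.*

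*Proof.* Give $Z_n$ the canonical Spin$^c$ structure on $M^{(n)}$, and on $W$ the structure used in Proposition 3.1. For an almost complex manifold bounded by a homology sphere, the number $c^2-2\chi-3\sigma$ depends only on the structure along the boundary. So it has the same value for $Z_n$ as for $X_0$, namely $-4$.

By Theorem 4.4, the Dehn twist has infinite order. It is supported in a collar of $\partial M^{(n)}$ and acts trivially on $H_2(M^{(n)})$. It is therefore topologically isotopic to the identity, by [OP].

The torus $T$ lifts to two tori $T_1,T_2\subset E(3)$. They lie over disjoint circles in $S^2$, each enclosing twelve critical values with trivial monodromy on the closed fibre. These circles exhibit $E(3)$ as a symplectic sum of three copies of $E(1)$. The $T_i$ are rim tori of this sum, and so are Lagrangian. They have dual spheres in disjoint copies of $M_7$, so their classes are linearly independent. By [G1, Lemma 1.6] they can be made symplectic, with any prescribed orientations.

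Consequently $Z_n$ is doubly covered by a symplectic sum $\widetilde Z_n$ of $E(3)$ with two copies of $E(n)$. This cover is simply connected, so $\pi_1Z_n=\mathbf Z/2$. The Euler characteristic and signature then give $b^+(Z_n)=2n+2$.

Usher [U] proved that a symplectic sum along surfaces of positive genus is minimal, unless a summand has an exceptional sphere disjoint from the surface, or is a sphere bundle with the surface as a section. Neither exception occurs here: $E(n)$ is minimal for $n\geq2$, and every exceptional sphere in $E(1)$ meets the fibre. So $\widetilde Z_n$ is minimal. A simply connected minimal symplectic four-manifold with $b^+>1$ is irreducible [Kot]. Lemma 4.2 now shows that $Z_n$ is irreducible. The remaining case $b^+=2$ is Theorem 4.3. ∎

## References

[AGV] V. Arnold, S. Gusein-Zade and A. Varchenko, *Singularities of differentiable maps, II*, Birkhäuser, 1988.

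[AKMR] D. Auckly, H. J. Kim, P. Melvin and D. Ruberman, Stable isotopy in four dimensions, J. London Math. Soc. 91 (2015).

[B1] D. Baraglia, Constraints on families of smooth 4-manifolds from Bauer-Furuta invariants, Algebr. Geom. Topol. 21 (2021).

[B2] D. Baraglia, Non-trivial smooth families of K3 surfaces, Math. Ann. 387 (2023).

[B3] D. Baraglia, On the mapping class groups of simply connected smooth 4-manifolds, Algebr. Geom. Topol. 26 (2026), 1635–1653.

[BK1] D. Baraglia and H. Konno, A gluing formula for families Seiberg-Witten invariants, Geom. Topol. 24 (2020).

[BK2] D. Baraglia and H. Konno, Irreducible 4-manifolds can admit exotic diffeomorphisms, preprint (2024).

[BKZ] M. Beke, L. Koltai and S. Zampa, New exotic four-manifolds with $\mathbf Z/2\mathbf Z$ fundamental group, preprint (2023).

[BT] D. Baraglia and J. Tomlin, Exotic diffeomorphisms of 4-manifolds with $b_+=2$, preprint (2024).

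[FS] R. Fintushel and R. Stern, Knots, links, and 4-manifolds, Invent. Math. 134 (1998), 363–400.

[G1] R. Gompf, A new construction of symplectic manifolds, Ann. of Math. 142 (1995), 527–595.

[G2] R. Gompf, Spin$^c$-structures and homotopy equivalences, Geom. Topol. 1 (1997), 41–50.

[GS] R. Gompf and A. Stipsicz, *4-manifolds and Kirby calculus*, Amer. Math. Soc., 1999.

[HK] I. Hambleton and M. Kreck, Cancellation, elliptic surfaces and algebraic structures on certain four-manifolds, J. Reine Angew. Math. 444 (1993).

[KLMM1] H. Konno, J. Lin, A. Mukherjee and J. Muñoz-Echániz, On four-dimensional Dehn twists and Milnor fibrations, arXiv:2409.11961.

[KLMM2] H. Konno, J. Lin, A. Mukherjee and J. Muñoz-Echániz, Constraints on Lefschetz fibrations with four-dimensional fibers from Seiberg-Witten theory, preprint (2025).

[KM] P. Kronheimer and T. Mrowka, The Dehn twist on a sum of two K3 surfaces, Math. Res. Lett. 27 (2020).

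[Ko] H. Konno, The homology of moduli spaces of 4-manifolds may be infinitely generated, Forum Math. Pi 12 (2024).

[Kot] D. Kotschick, The Seiberg-Witten invariants of symplectic four-manifolds (after C. H. Taubes), Séminaire Bourbaki, Astérisque 241 (1997).

[LL] T.-J. Li and A.-K. Liu, Family Seiberg-Witten invariants and wall crossing formulas, Comm. Anal. Geom. 9 (2001), 777–823.

[Mi] J. Milnor, *Singular points of complex hypersurfaces*, Princeton University Press, 1968.

[OP] P. Orson and M. Powell, Mapping class groups of simply connected 4-manifolds with boundary, arXiv:2207.05986.

[Q] H. Qiu, Exotic diffeomorphisms on 4-manifolds with $b_2^+=2$, preprint (2024).

[R1] D. Ruberman, An obstruction to smooth isotopy in dimension 4, Math. Res. Lett. 5 (1998), 743–758.

[R2] D. Ruberman, A polynomial invariant of diffeomorphisms of 4-manifolds, Geom. Topol. Monogr. 2 (1999).

[SS] A. Stipsicz and Z. Szabó, Definite four-manifolds with exotic smooth structures, J. Reine Angew. Math. (2024).

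[U] M. Usher, Minimality and symplectic sums, Int. Math. Res. Not. (2006).

[W] S. Wang, A vanishing theorem for Seiberg-Witten invariants, Math. Res. Lett. 2 (1995).

[YZ] Q. You and Z. Zhang, Exotic diffeomorphisms and the filling-in problem for complex surfaces, arXiv:2611.37543.
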